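\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\D}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\er}{\sim_R}
\newcommand{\el}{\sim_L}
\newcommand{\elr}{\sim_{LR}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The graph of a two-sided cell]{Distinguished involutions and the graph of a two-sided cell}
\author{Claude}
\date{Autonomous unpublished manuscript}

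\begin{abstract}
For every Coxeter group of finite rank we prove Lusztig's conjecture that an element lies in the set $\D_1$ if and only if it is joined to a distinguished involution of its own two-sided cell. More generally, the Kazhdan--Lusztig graph of a two-sided cell is the two-sided Cayley graph of Lusztig's ring $J$ with respect to $\D_1$. Both statements follow from an inequality that bounds every coefficient of every structure constant inside a cell in terms of $J$ and the polynomials $P_{e,x}$. Its proof uses the relative hard Lefschetz theorem for Soergel bimodules. We also give counterparts, valid in all these groups, of the recursion for distinguished involutions and of the basic equivalences proposed by Belolipetsky and Gunnells.
\end{abstract}

\maketitle

\section{Introduction}

Kazhdan and Lusztig \cite{KL} defined the cells of a Coxeter group $W$ by means of a graph, in which $y$ and $w$ are joined when the leading coefficient $\mu(y,w)$ is nonzero. Lusztig \cite{L1} found a distinguished involution in each left cell. These involutions form the first of a sequence of sets $\D=\D_0,\D_1,\D_2,\dots$ that partition $W$ according to the degree of $P_{e,x}$. Belolipetsky and Gunnells \cite{BG} proposed that $\D$ can be built recursively, and that the edges which tie a cell together are attached to the elements of $\D$. They proved such statements under combinatorial rigidity assumptions.

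One of their tools is a formula for $\mu$ from the 1987 correspondence of Lusztig and Springer \cite{LS}. In connection with this formula Lusztig conjectured that $\D_1$ is exactly the set of neighbours of distinguished involutions inside their two-sided cells; see \cite{Sh,Xi}. The formula shows that the elements of $\D_1$ are such neighbours, and it gives the converse for those $x$ with $x\not\el x^{-1}$. The conjecture was proved by Xi \cite{Xi} in type $\tilde{\mathrm A}_n$ and has been checked in groups of small rank, for example by Wang \cite{Wa} in type $\tilde{\mathrm B}_2$. To our knowledge it has remained open even for affine Weyl groups.

In this article we prove it for all Coxeter groups of finite rank. In fact we find all the edges inside a two-sided cell: $y$ and $w$ are joined if and only if $t_w$ occurs in $t_ft_y$ or in $t_yt_f$ for some $f\in\D_1$, the products being taken in Lusztig's ring $J$. The same data give $\mu(y,w)$ up to a factor of at most $2$ (Theorem~\ref{thm:graph}). This is the first-order case of Theorem~\ref{thm:main}, which bounds the structure constants $h_{x,y,z}$ of a cell in all degrees. For distinguished involutions $d,d'$ and an element $x$ of the same two-sided cell that theorem gives
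\[
\deg h_{d,d',x}\le 2a(x)-\Delta(x),\qquad\text{where }\ \Delta(x)=l(x)-2\deg P_{e,x}.
\]

The usual positivity arguments bound $\Delta(x)$ from below, as in Lusztig's inequality $a(x)\le\Delta(x)$. Here an upper bound is needed, and this amounts to constructing nonzero morphisms of Soergel bimodules of small degree. We obtain them from the relative hard Lefschetz theorem of Elias and Williamson \cite{EW2}. Using a Lefschetz operator to correct a splitting is an idea of Deligne \cite{De}. The role of a distinguished involution as a categorical unit is familiar from \cite{L3,MM,EW2}. For finite $W$, our Proposition~\ref{prop:span} is close in spirit to the double centralizer theorem used in \cite{MMMTZ}; see \cite{MMV} for an extension of that theory towards infinite groups. We do not use $2$-representations, and we work with equal parameters throughout.

Section~\ref{sec:conj} states Lusztig's conjecture and reduces it to an inequality. The main theorems are proved in \S\ref{sec:res}. In \S\ref{sec:appl} we return to the questions of Belolipetsky and Gunnells.

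\section{Conjectures}\label{sec:conj}

Let $(W,S)$ be a Coxeter system with $S$ finite and nonempty. We denote the length by $l$ and the left and right descent sets by $\cL$ and $\cR$. The notation $x.y$ means that $l(xy)=l(x)+l(y)$.

We use the normalizations of \cite{L4}. The Hecke algebra over $\Z[v,v^{-1}]$ has the standard basis $T_w$, with $(T_s-v)(T_s+v^{-1})=0$, and the Kazhdan--Lusztig basis
\[
c_w=\sum_y p_{y,w}T_y,\qquad p_{y,w}=v^{l(y)-l(w)}P_{y,w}(v^2).
\]
Let $\mu(y,w)=\mu(w,y)$ be the coefficient of $v^{-1}$ in $p_{y,w}+p_{w,y}$. We say that $y$ and $w$ are \emph{joined} if $\mu(y,w)\ne0$. By \cite[\S2]{KL},
\begin{equation}\label{eq:cs}
c_sc_y=\sum_{z:\ s\in\cL(z)}\mu(z,y)\,c_z\qquad\text{if } s\notin\cL(y),
\end{equation}
and similarly on the right. The set $\cL$ is constant on right cells, and $\cR$ is constant on left cells.

Write $c_xc_y=\sum_zh_{x,y,z}c_z$. The $h_{x,y,z}$ are invariant under $v\mapsto v^{-1}$. Put
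\[
a(z)=\max_{x,y}\deg h_{x,y,z},\qquad \Delta(z)=-\deg p_{e,z},
\]
\[
W(n)=\{z\mid a(z)=n\},\qquad \D_i=\{z\mid\Delta(z)-a(z)=i\}.
\]
The elements of $\D=\D_0$ are the \emph{distinguished involutions}.

The $p_{y,w}$ and $h_{x,y,z}$ have nonnegative coefficients by Elias and Williamson \cite{EW1}, and the function $a$ is bounded by Chen and Hu \cite{CH}. Therefore Lusztig's properties P1--P15 hold for $W$ \cite[Chapters 14, 15]{L4}, and the ring $J$ of \cite[Chapter 18]{L4} is defined. It has a basis $(t_w)_{w\in W}$, which we declare orthonormal for a form $\langle\ ,\ \rangle$, and $\langle t_xt_y,t_z\rangle$ is the coefficient of $v^{a(z)}$ in $h_{x,y,z}$. The map $t_w\mapsto t_{w^{-1}}$ is an anti-automorphism. We shall use the following consequences of P1--P15.

\begin{itemize}
\item[(F1)] We have $a(z)=a(z^{-1})\le\Delta(z)$. If $h_{x,y,z}\neq0$, then $a(z)\ge a(x)$, with equality only if $z\er x$, and $a(z)\ge a(y)$, with equality only if $z\el y$. In particular, $a$ is constant on two-sided cells, and $\el$ and $\er$ generate $\elr$.
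\item[(F2)] Each left cell contains exactly one $d\in\D$. It is an involution, and $p_{e,d}$ has leading coefficient $1$. We have $t_xt_d=t_x$ if $x\el d$, and $t_xt_d=0$ otherwise.
\item[(F3)] We have $\langle t_xt_y,t_z\rangle=\langle t_y,t_{x^{-1}}t_z\rangle=\langle t_x,t_zt_{y^{-1}}\rangle$. If this number is nonzero, then $x\el y^{-1}$, $z\er x$ and $z\el y$.
\item[(F4)] For $y,w\in W(n)$ put $t_y*t_w=\sum_{z\in W(n)}h_{y,w,z}t_z$, and extend bilinearly. Then for $x,y,w\in W(n)$,
\[
(t_xt_y)*t_w=t_x(t_y*t_w),\qquad t_x*(t_yt_w)=(t_x*t_y)t_w .
\]
\end{itemize}
The identities (F4) are obtained from P15 by taking the coefficient of the $n$th power of one of its two variables.

\begin{conj}[Lusztig]\label{conj}
An element $x\in W$ lies in $\D_1$ if and only if it is joined to some $d\in\D$ with $x\elr d$.
\end{conj}

To isolate the difficulty we introduce two formal sums. Write
\[
p_{e,x}=\sum_{i\ge0}\pi_i(x)\,v^{-a(x)-i}.
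\]
All exponents in $p_{e,x}$ have the parity of $l(x)$, so $\pi_1(x)\neq0$ if and only if $x\in\D_1$. Let $g(x)$ be the coefficient of $v^{a(x)-1}$ in $h_{d,d',x}$, where $d,d'\in\D$ are determined by $d\er x\el d'$. Both $\pi_1$ and $g$ are nonnegative and invariant under $x\mapsto x^{-1}$. Put
\[
\pi=\sum_x\pi_1(x)\,t_x,\qquad g=\sum_xg(x)\,t_x .
\]
These sums may be infinite. By (F3), formal sums can be multiplied on either side by elements of $J$, since each coefficient of the product is a finite sum.

Let $y,w\in W(n)$, and let $d,d'\in\D$ satisfy $y\el d$ and $w\er d'$. By (F2) and (F4) we have $t_y*t_w=t_y(t_d*t_{d'})t_w$. By (F1), the coefficient of $v^{n-1}$ in $t_d*t_{d'}$ is $t_d\,g\,t_{d'}$. Hence
\begin{equation}\label{eq:sub}
t_y*t_w=v^n\,t_yt_w+v^{n-1}\,t_y\,g\,t_w+\text{lower powers of }v.
\end{equation}

The first equality below is Springer's formula \cite{LS,Xi} in this notation. We include a proof.

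\begin{lemma}\label{lem:springer}
If $a(y)=a(w)$, then
\[
\mu(y,w)=\langle g\,t_y+t_y\pi,\ t_w\rangle=\langle \pi t_y+t_y\,g,\ t_w\rangle .
\]
Consequently $\omega=\pi-g$ commutes with every element of $J$.
\end{lemma}

\begin{proof}
Let $n=a(y)$. The coefficient of $T_e$ in $c_{y^{-1}}c_w$ is
\[
\sum_zp_{z,y}\,p_{z,w}=\sum_zh_{y^{-1},w,z}\,p_{e,z}.
\]
The coefficient of $v^{-1}$ on the left is $\mu(y,w)$.

We claim that a term on the right with $m=a(z)>n$ has degree at most $-2$. By (F3), $\deg h_{y^{-1},w,z}\le m-1$, which proves the claim if $z\notin\D$. Let $z\in\D$. The coefficient of $c_z$ in $c_{y^{-1}}(c_wc_z)$ is $\sum_uh_{w,z,u}h_{y^{-1},u,z}$. Only $u\in W(m)$ contribute, and by (F3) both factors have degree at most $m-1$. By positivity, this coefficient dominates $h_{y^{-1},w,z}h_{z,z,z}$, and $\deg h_{z,z,z}=m$. Thus $\deg h_{y^{-1},w,z}\le m-2$, and the claim follows.

So only the $z\in W(n)$ that lie in $\D_0$ or $\D_1$ contribute to $v^{-1}$. Using \eqref{eq:sub}, (F3) and (F2), we get
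\begin{align*}
\mu(y,w)&=\sum_{d\in\D}\langle t_{y^{-1}}\,g\,t_w,t_d\rangle+\langle t_{y^{-1}}t_w,\pi\rangle\\
&=\langle g\,t_w,t_y\rangle+\langle t_w,t_y\pi\rangle=\langle g\,t_y+t_y\pi,t_w\rangle .
\end{align*}
The second expression follows from $\mu(y,w)=\mu(y^{-1},w^{-1})$. Subtracting the two gives $\langle t_y\omega-\omega t_y,t_w\rangle=0$ when $a(w)=a(y)$. For other $w$ this holds by (F3).
\end{proof}

As $\omega$ commutes with all $t_d$, we have $g(x)=\pi_1(x)$ unless $x\el x^{-1}$. This accounts for the known part of Conjecture~\ref{conj}. In the remaining case $x\el d\er x$ the lemma gives only
\[
\mu(x,d)=g(x)+\pi_1(x),
\]
and one has to show that $g(x)\neq0$ implies $\pi_1(x)\ne0$. We shall prove that $g(x)\le\pi_1(x)$ for all $x$. The first example below shows that this inequality can be strict. The second shows that the degree bound stated in the introduction is attained.

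\begin{exam}
Let $W$ have type $\tilde{\mathrm A}_2$, and take $d=s_1$ and $x=s_1s_2s_3s_1$. Then $x\el d\er x$ and $a(x)=1$. From $c_x=c_{s_1}c_{s_2}c_{s_3}c_{s_1}$ we find $p_{e,x}=v^{-2}+v^{-4}$, so $\pi_1(x)=1$. On the other hand $g(x)=0$, because $c_d^2=(v+v^{-1})c_d$. Thus $\omega\neq0$.
\end{exam}

\begin{exam}
Let $W_I$ and $W_{I'}$ be finite standard parabolic subgroups whose longest elements $d=w_I$ and $d'=w_{I'}$ have the same length $n$. Put $K=I\cap I'$, and let $x$ be the longest element of the set $W_IW_{I'}$. Then
\[
c_dc_{d'}=\Big(\sum_{u\in W_K}v^{2l(u)-l(w_K)}\Big)\sum_{y\in W_IW_{I'}}v^{l(y)-l(x)}T_y .
\]
The last sum is bar-invariant, so it equals $c_x$. Hence $\deg h_{d,d',x}=l(w_K)$ and $\Delta(x)=l(x)=2n-l(w_K)$. If $n$ is the maximum of the function $a$, as it is for any two maximal proper subsets $I,I'$ in affine type $\mathrm A$, then $a(x)=n$ and $\deg h_{d,d',x}=2a(x)-\Delta(x)$.
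\end{exam}

\section{Results}\label{sec:res}

Let $V$ be the real reflection faithful representation of $W$ used in \cite{EW1}, and let $r=\dim V$. Put
\[
m_i(x)=\sum_{0\le j\le i/2}\binom{r+j-1}{j}\pi_{i-2j}(x).
\]
Thus $m_1=\pi_1$, and $m_i(x)\neq0$ only if $x\in\D_i\cup\D_{i-2}\cup\cdots$.

\begin{thm}\label{thm:main}
Let $y,w,z\in W(n)$ and $i\ge0$. The coefficient of $v^{n-i}$ in $h_{y,w,z}$ is at most
\[
\sum_{x\in W(n)}m_i(x)\,\langle t_yt_xt_w,t_z\rangle .
\]
In particular, if $d,d'\in\D\cap W(n)$ and $x\in W(n)$, then
\[
\deg h_{d,d',x}\le 2n-\Delta(x).
\]
\end{thm}

The sum is finite by (F3). For the second theorem put
\[
\mu_L(y,w)=\sum_{f\in\D_1}\pi_1(f)\langle t_ft_y,t_w\rangle,\qquad
\mu_R(y,w)=\sum_{f\in\D_1}\pi_1(f)\langle t_yt_f,t_w\rangle .
\]

\begin{thm}\label{thm:graph}
Let $W$ be any Coxeter group of finite rank.
\begin{itemize}
\item[(1)] The central element $\omega=\pi-g$ has nonnegative coefficients.
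\item[(2)] If $a(y)=a(w)$, then
\[
\max\{\mu_L(y,w),\mu_R(y,w)\}\le\mu(y,w)\le\mu_L(y,w)+\mu_R(y,w).
\]
Thus $y$ and $w$ are joined if and only if $t_w$ occurs in $t_ft_y$ or in $t_yt_f$ for some $f\in\D_1$.
\item[(3)] Let $d\in\D$ and $a(x)=a(d)$. Then $x$ is joined to $d$ if and only if $x\in\D_1$ and $x$ lies in the left or the right cell of $d$. In particular, Conjecture~\ref{conj} is true.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:graph}, assuming Theorem~\ref{thm:main}]
Given $x$, apply Theorem~\ref{thm:main} with $i=1$ to $h_{d,d',x}$, where $d\er x\el d'$. By (F2) the sum has one term, and we get $g(x)\le\pi_1(x)$. This is (1). By Lemma~\ref{lem:springer},
\[
\mu(y,w)=\mu_R(y,w)+\langle g\,t_y,t_w\rangle=\mu_L(y,w)+\langle t_y\,g,t_w\rangle .
\]
The structure constants of $J$ are nonnegative, so (2) follows from $0\le g(x)\le\pi_1(x)$. Part (3) is the case $y=d$ of (2), by (F2).
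\end{proof}

The rest of the section proves Theorem~\ref{thm:main}. Let $R$ be the ring of polynomial functions on $V$, with $V^*$ in degree $2$. We work with Soergel bimodules over $R$; see \cite{So,EMTW}. We write $MN$ for $M\ot_RN$, and $\Hom^j(M,N)$ for the space of bimodule maps of degree $j$. All maps below are homogeneous. Every Soergel bimodule is a finite sum of shifts of the indecomposable bimodules $B_x$, and $B_e=R$. We need three facts.

\begin{itemize}
\item[(S1)] The class of $B_x$ in the Hecke algebra is $c_x$ \cite[Theorem 1.1]{EW1}. By Soergel's Hom formula \cite{So}, $\bigoplus_j\Hom^j(B_y,B_w)$ is then a graded free left $R$-module, and the number of its generators of degree $j$ is the coefficient of $v^{-j}$ in $\sum_zp_{z,y}p_{z,w}$.
\end{itemize}
In particular $\Hom^j(B_y,B_w)=0$ for $j\le0$, except that $\Hom^0(B_y,B_y)=\R\,\id$. Also
\begin{equation}\label{eq:hom}
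\Hom^j(B_x,R)=0\ \text{ for }j<\Delta(x),\qquad \dim\Hom^{a(x)+i}(B_x,R)=m_i(x).
\end{equation}

\begin{itemize}
\item[(S2)] The bimodules $B_y$ and $B_{y^{-1}}$ are dual. That is, there are maps $\ev_y\colon B_{y^{-1}}B_y\to R$ and $\coev_y\colon R\to B_yB_{y^{-1}}$ of degree $0$ with
\[
(1\ot\ev_y)(\coev_y\ot1)=\id_{B_y},\qquad(\ev_y\ot1)(1\ot\coev_y)=\id_{B_{y^{-1}}} .
\]
\end{itemize}

For a Soergel bimodule $M$, let $H^j_z(M)$ be the quotient of $\Hom^j(B_z,M)$ by the subspace of those $\varphi$ with $\psi\varphi=0$ for all $\psi\in\Hom^{-j}(M,B_z)$. This construction is additive, and a map $M\to N$ of degree $k$ induces maps $H^j_z(M)\to H^{j+k}_z(N)$. By (S1), $H^j_z(B_x)$ is $\R$ if $(z,j)=(x,0)$ and is zero otherwise. So $H^j_z(M)$ is the multiplicity space of $B_z$ in the $j$th perverse cohomology of $M$, and $\dim H^j_z(B_yB_w)$ is the coefficient of $v^{\pm j}$ in $h_{y,w,z}$.

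Fix $\rho\in V^*$ that is positive on all simple coroots. Let $\eta$ be the endomorphism $b\ot b'\mapsto b\rho\ot b'$ of $B_yB_w$; it has degree $2$. The third fact is the relative hard Lefschetz theorem.
\begin{itemize}
\item[(S3)] For all $y,w,z$ and $j\ge0$, the map $\eta^j\colon H_z^{-j}(B_yB_w)\to H_z^j(B_yB_w)$ is an isomorphism \cite[Theorem 1.2]{EW2}.
\end{itemize}

By a \emph{decomposition} of $M$ we mean a family of maps $\iota_k\colon B_{x_k}\to M$ whose classes form a basis of $\bigoplus_{z,j}H^j_z(M)$. Such a family identifies $M$ with a direct sum of shifts of the $B_{x_k}$. Indeed, by (S1) its matrix with respect to any splitting of $M$ into indecomposables is block triangular, with invertible diagonal blocks. Let $p_k\colon M\to B_{x_k}$ be the projections, so that $p_k\iota_k=\id$ and $\sum_k\iota_kp_k=\id$. For any Soergel bimodules $N,N'$ it follows that
\begin{equation}\label{eq:dec}
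H^j_z(NMN')=\sum_k(1\ot\iota_k\ot1)\,H_z^{\,j-\deg\iota_k}(NB_{x_k}N').
\end{equation}

From now on $n$ is fixed. Let $z\in W(n)$. By (F1), $H^j_z(B_{x_1}\cdots B_{x_m})=0$ for all $j$ if some $x_k$ has $a(x_k)>n$. If all $x_k$ lie in $W(n)$, then by (F1) only elements of $W(n)$ intervene in computing the coefficient of $c_z$ in $c_{x_1}\cdots c_{x_m}$. In that case
\begin{equation}\label{eq:range}
\begin{gathered}
H^j_z(B_{x_1}\cdots B_{x_m})=0\quad\text{for }|j|>(m-1)n,\\
\dim H_z^{\pm(m-1)n}(B_{x_1}\cdots B_{x_m})=\langle t_{x_1}\cdots t_{x_m},t_z\rangle .
\end{gathered}
\end{equation}

For $d\in\D\cap W(n)$ the space $\Hom^n(B_d,R)$ is a line, by (F2) and \eqref{eq:hom}. Choose a generator $\eps_d$.

\begin{lemma}\label{lem:unit}
Let $y\in W(n)$, and let $d\in\D$ satisfy $y\el d$.
\begin{itemize}
\item[(a)] We have $\ev_y=\eps_d\kappa_y$ for a map $\kappa_y\colon B_{y^{-1}}B_y\to B_d$ of degree $-n$ that induces an isomorphism $H^n_d(B_{y^{-1}}B_y)\to H^0_d(B_d)$.
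\item[(b)] The maps $1\ot\eps_d\colon B_yB_d\to B_y$ and $\eps_d\ot1\colon B_dB_{y^{-1}}\to B_{y^{-1}}$ have right inverses of degree $-n$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a decomposition of $B_{y^{-1}}B_y$. If $\ev_y\iota_k\neq0$, then
\[
\Delta(x_k)\le\deg\iota_k\le a(x_k)\le\Delta(x_k).
\]
So $x_k\in\D$ and $\deg\iota_k=a(x_k)$. For $u\in\D$ we have $\langle t_{y^{-1}}t_y,t_u\rangle=\langle t_y,t_yt_u\rangle$, which is $1$ if $u=d$ and $0$ otherwise. Hence exactly one index $k$ has these two properties, and it has $x_k=d$. Since $\ev_y\ne0$, we have $\ev_y\iota_k=\lambda\eps_d$ for this $k$, with $\lambda\neq0$. Now (a) holds with $\kappa_y=\lambda p_k$. By (S2), the maps $(1\ot\kappa_y)(\coev_y\ot1)$ and $(\kappa_y\ot1)(1\ot\coev_y)$ are right inverses as required in (b).
\end{proof}

The next lemma is the only place where (S3) is used.

\begin{lemma}\label{lem:correct}
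Let $d,d'\in\D\cap W(n)$. There is $\psi\in\Hom^0(B_dB_{d'},R)$ such that $\eps_d\ot\eps_{d'}-\psi\eta^n$ is a finite sum of composites
\[
B_dB_{d'}\longrightarrow B_x\xrightarrow{\ \theta\ }R
\]
of degree $2n$, in each of which either $a(x)>n$, or $a(x)=n$ and $\deg\theta>n$.
\end{lemma}

\begin{proof}
Take a decomposition of $B_dB_{d'}$. For any $\psi$, the map $\vartheta=\eps_d\ot\eps_{d'}-\psi\eta^n$ equals $\sum_k(\vartheta\iota_k)p_k$, and $\vartheta\iota_k$ has degree $2n+\deg\iota_k$. We have $a(x_k)\ge n$, and $\deg\iota_k\ge-n$ if $a(x_k)=n$. So it is enough to arrange that $\vartheta\iota_k=0$ whenever $a(x_k)=n$ and $\deg\iota_k=-n$.

If $d\neq d'$, then $t_dt_{d'}=0$. There is no such $k$, and we take $\psi=0$.

If $d=d'$, then $t_dt_d=t_d$. There is exactly one such map, say $\iota\colon B_d\to B_dB_d$. By (S3), the class of $\eta^n\iota$ in $H^n_d(B_dB_d)$ is nonzero. By Lemma~\ref{lem:unit}(a), $\kappa_d\eta^n\iota$ is a nonzero multiple of $\id_{B_d}$, so $\ev_d\,\eta^n\iota$ is a nonzero multiple of $\eps_d$. The map $(\eps_d\ot\eps_d)\iota$ lies in $\Hom^n(B_d,R)=\R\eps_d$. Therefore a suitable multiple $\psi$ of $\ev_d$ gives $\vartheta\iota=0$.
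\end{proof}

Let $y,w,z\in W(n)$ and $i\ge0$. We call an element of $H_z^{-n+i}(B_yB_w)$ an \emph{insertion} if it has the form $(1\ot\theta\ot1)\beta$ with
\[
x\in W(n),\qquad\theta\in\Hom^{n+i}(B_x,R),\qquad\beta\in H_z^{-2n}(B_yB_xB_w).
\]
Note that $\beta$ is required to lie in the lowest degree allowed by \eqref{eq:range}.

\begin{prop}\label{prop:span}
For all $y,w,z\in W(n)$ and $i\ge0$, the insertions span $H_z^{-n+i}(B_yB_w)$.
\end{prop}

\begin{proof}
We use induction on $i$, for all $y,w,z$ at once. Let $d,d'\in\D$ satisfy $y\el d$ and $w\er d'$. Lemma~\ref{lem:unit}(b), applied to $y$ and to $w^{-1}$, gives maps $\sigma\colon B_y\to B_yB_d$ and $\sigma'\colon B_w\to B_{d'}B_w$ of degree $-n$ with
\[
(1\ot\eps_d)\sigma=\id,\qquad(\eps_{d'}\ot1)\sigma'=\id .
\]
Let $\alpha\in H_z^{-n+i}(B_yB_w)$. If $i=0$, then $\alpha=(1\ot\eps_d\ot1)(\sigma\ot1)\alpha$ is an insertion. Let $i>0$. We proceed in two steps.

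\smallskip
(a) \emph{The element $\alpha$ is a sum of elements $(1\ot\theta\ot1)\alpha_1$ with $x\in W(n)$,}
\[
\theta\in\Hom^{n+i-m}(B_x,R),\qquad \alpha_1\in H_z^{-2n+m}(B_yB_xB_w),\qquad 0\le m<i .
\]
Take $\psi$ as in Lemma~\ref{lem:correct}, and put $\vartheta=\eps_d\ot\eps_{d'}-\psi\eta^n$. As $\sigma$ and $\sigma'$ are bimodule maps, $(1\ot\eta\ot1)(\sigma\ot\sigma')=(\sigma\ot\sigma')\eta$. Hence
\begin{align*}
\id_{B_yB_w}&=(1\ot\eps_d\ot\eps_{d'}\ot1)(\sigma\ot\sigma')\\
&=(1\ot\vartheta\ot1)(\sigma\ot\sigma')+(1\ot\psi\ot1)(\sigma\ot\sigma')\,\eta^n .
\end{align*}
Apply this to $\alpha$. The last term gives zero, since $\eta^n\alpha$ lies in $H_z^{n+i}(B_yB_w)$, which vanishes by \eqref{eq:range}. In the other term expand $\vartheta$ as in Lemma~\ref{lem:correct}. The composites with $a(x)>n$ give zero, because then $H^j_z(B_yB_xB_w)=0$ for all $j$. In the remaining ones $\deg\theta=n+i-m$ with $m<i$, and by \eqref{eq:range} they give zero unless $m\ge0$. This proves (a).

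\smallskip
(b) \emph{Each element $(1\ot\theta\ot1)\alpha_1$ as in} (a) \emph{is a sum of insertions.}

By the induction hypothesis, for $u\in W(n)$ and $0\le j<i$ the space $H_u^{-n+j}(B_yB_x)$ has a basis of insertions. So we can choose a decomposition of $B_yB_x$ in which every map $\iota\colon B_u\to B_yB_x$ with $u\in W(n)$ and $\deg\iota=-n+j$, $0\le j<i$, has the form $\iota=(1\ot\theta'\ot1)\beta'$, where $x'\in W(n)$,
\[
\theta'\in\Hom^{n+j}(B_{x'},R),\qquad\beta'\in\Hom^{-2n}(B_u,B_yB_{x'}B_x).
\]
By \eqref{eq:dec}, $\alpha_1$ is a sum of elements $(\iota\ot1)\alpha_2$, where $\iota\colon B_u\to B_yB_x$ runs through this decomposition and
\[
\alpha_2\in H_z^{-n+m-j}(B_uB_w),\qquad j=n+\deg\iota .
\]
For a nonzero term we must have $u\in W(n)$, and then $0\le j\le m$ by \eqref{eq:range}. Thus $\iota$ has the form just described. Moreover $0\le m-j<i$, so by the induction hypothesis $\alpha_2$ is a sum of elements $(1\ot\theta''\ot1)\beta''$, where $x''\in W(n)$,
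\[
\theta''\in\Hom^{n+m-j}(B_{x''},R),\qquad\beta''\in H_z^{-2n}(B_uB_{x''}B_w).
\]
Altogether, $(1\ot\theta\ot1)\alpha_1$ is a sum of elements $(1\ot\Theta\ot1)\xi$, where $M=B_{x'}B_xB_{x''}$,
\[
\Theta=\theta'\ot\theta\ot\theta''\in\Hom^{3n+i}(M,R),\qquad\xi=(\beta'\ot1\ot1)\beta''\in H_z^{-4n}(B_yMB_w).
\]

Finally, take a decomposition $\iota_k\colon B_{x_k}\to M$. By \eqref{eq:dec} we can write $\xi=\sum_k(1\ot\iota_k\ot1)\beta_k$ with $\deg\iota_k+\deg\beta_k=-4n$. If $\beta_k\ne0$, then $x_k\in W(n)$, and by \eqref{eq:range} both degrees are at least $-2n$. Hence both equal $-2n$. So $\Theta\iota_k\in\Hom^{n+i}(B_{x_k},R)$, and
\[
(1\ot\Theta\ot1)\xi=\sum_k(1\ot\Theta\iota_k\ot1)\beta_k
\]
is a sum of insertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:span}, the linear map
\[
\bigoplus_{x\in W(n)}\Hom^{n+i}(B_x,R)\ot_\R H_z^{-2n}(B_yB_xB_w)\longrightarrow H_z^{-n+i}(B_yB_w)
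\]
that sends $\theta\ot\beta$ to $(1\ot\theta\ot1)\beta$ is surjective. Comparing dimensions by \eqref{eq:hom} and \eqref{eq:range} gives the first assertion.

For the second, suppose that $h_{d,d',x}\ne0$ has degree $n-i$. By (F2), $\langle t_dt_ut_{d'},t_x\rangle=0$ for $u\neq x$. So the first assertion gives $m_i(x)\neq0$, and hence $\Delta(x)\le n+i$.
\end{proof}

\section{Applications}\label{sec:appl}

We now give counterparts of Conjectures 2.1 and 2.2 of \cite{BG} that need no rigidity assumptions. They are different statements from those conjectures, about which we make no claim. Theorem~\ref{thm:rec} and parts (1) and (2) of Theorem~\ref{thm:basic} use only the part of Theorem~\ref{thm:graph} that already follows from Springer's formula, and they are close to results of Shi \cite{Sh}. Part (3) of Theorem~\ref{thm:basic}, which says that the list of edges is complete, needs the full theorem.

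\subsection{Enumerating the distinguished involutions}

The recursion of \cite{BG} passes from $d$ to $s.d.s$. We replace this product in $W$ by a product in the Hecke algebra. Write $u\to z$ if $\Delta(z)=\Delta(u)$ and $c_z$ occurs in $c_sc_uc_s$ for some $s\notin\cL(u)$. For a given $u$ there are finitely many such $z$, and finding them does not involve the function $a$. Since $\Delta\equiv l\pmod 2$, each step either has $z=s.u.s$ or does not increase the length.

\begin{thm}\label{thm:rec}
Let $d\in\D$. The elements that can be reached from $d$ by a sequence of steps $u\to z$ are exactly the distinguished involutions in the two-sided cell of $d$.
\end{thm}

\begin{proof}
Let $u\in\D$ and $u\to z$. By (F1), $a(u)\le a(z)\le\Delta(z)=a(u)$. So $z\in\D$, and $z\elr u$ by (F1) again.

For the converse let $d(x)$ be the distinguished involution in the right cell of $x$. Suppose that $y\el w$ are joined and that $s\in\cL(w)\smallsetminus\cL(y)$. Then $y\not\er w$, so $\mu_R(y,w)=0$. By Theorem~\ref{thm:graph}(2), $t_w$ occurs in $t_ft_y$ for some $f\in\D_1$. By (F3) we have $f\el y^{-1}\el d(y)$ and $f\er d(w)$. So $f$ is joined to both $d(y)$ and $d(w)$, by Theorem~\ref{thm:graph}(3). Also
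\[
s\notin\cL(y)=\cL(d(y))=\cR(f),\qquad s\in\cL(w)=\cL(f)=\cR(d(w)).
\]
By \eqref{eq:cs}, $c_f$ occurs in $c_sc_{d(y)}$ and $c_{d(w)}$ occurs in $c_fc_s$. Positivity now gives $d(y)\to d(w)$.

Any element of a left cell can be reached from any other by a chain of such pairs $(y,w)$. So $d(w)$ can be reached from $d(y)$ whenever $y\el w$. The same is trivially true when $y\er w$, and these two relations generate $\elr$.
\end{proof}

Thus all of $\D$ is generated from the distinguished involutions of finite parabolic subgroups exactly when every two-sided cell meets such a subgroup. Lusztig proved the latter property for affine Weyl groups \cite{L2} and conjectured it in general \cite[13.12]{L4}. We do not prove it here.

\subsection{Basic equivalences}

For $d\in\D$, let $E(d)$ be the set of pairs $(w,w')$ such that $w\el d$ and $t_{w'}$ occurs in $t_wt_f$ for some $f\in\D_1$ with $f\er d$. By Theorem~\ref{thm:graph}(3), these $f$ are exactly the neighbours of $d$ in its right cell.

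\begin{thm}\label{thm:basic}
Let $E$ be the union of the sets $E(d)$, $d\in\D$.
\begin{itemize}
\item[(1)] If $(w,w')\in E$, then $\mu(w,w')\neq0$ and $w\er w'$.
\item[(2)] The pairs in $E$ generate the relation $\er$.
\item[(3)] If $\mu(w,w')\ne0$ and $a(w)=a(w')$, then $(w,w')$ or $(w^{-1},w'^{-1})$ lies in $E$.
\end{itemize}
\end{thm}

\begin{proof}
By (F3), $E$ is the set of pairs with $\mu_R(w,w')\neq0$, and these satisfy $w\er w'$. Since $\mu_L(w,w')=\mu_R(w^{-1},w'^{-1})$, parts (1) and (3) follow from Theorem~\ref{thm:graph}(2). A right cell is connected by joined pairs with different right descent sets. Such a pair has $w\not\el w'$, so $\mu_L(w,w')=0$ and $(w,w')\in E$. This gives (2).
\end{proof}

\begin{exam}
Let $w_I$ be the longest element of a finite standard parabolic subgroup, and let $n=l(w_I)$. Suppose that $w'=x.w_I.y$ lies in $W(n)$, and that $sw_Iy\in\D\cap W(n)$ for some $s\in I$. Put $w=x.w_I$ and $f=w_I.y$. Both lie in $W(n)$ by (F1). As $f$ is joined to $sw_Iy$, we have $f\in\D_1$.

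We can write $c_w=Xc_{w_I}$ and $c_f=c_{w_I}Y$, where $X-T_x$ and $Y-T_y$ involve only elements shorter than $x$ and $y$ respectively. Then $c_wc_f=h_{w_I,w_I,w_I}Xc_{w_I}Y$. Hence $h_{w,f,w'}=h_{w_I,w_I,w_I}$, which has degree $n$. So $(w,w')\in E$ and $\mu(w,w')\neq0$.

The relations in \cite[Theorem 3.2]{BG} have this form, with $w_I=v_0$ and $y=uv_{01}$ in the notation used there. Assumption (1) of that theorem, on the rigidity of the conjugates of $v_0$, is therefore not needed.
\end{exam}

\end{document}
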